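\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\Htf}{\mathcal H_{\mathrm{tf}}}
\newcommand{\bH}{\overline{\mathcal H}}

\title[Generic measure equivalence superrigidity]{Generic limits of hyperbolic groups are measure equivalence superrigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $\Gamma$ is a Baire generic limit of non-cyclic torsion-free hyperbolic groups, then a countable group is measure equivalent to $\Gamma$ if and only if its quotient by some finite normal subgroup is isomorphic to $\Gamma$. The same holds for generic limits of non-elementary hyperbolic groups without nontrivial finite normal subgroups. In particular, continuum many measure equivalence classes of property (T) groups contain exactly one torsion-free group, and continuum many contain only torsion groups.

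In the torsion-free case we show that every $\Gamma$-valued cocycle, over every ergodic probability measure preserving action of $\Gamma$, is cohomologous to the trivial or the identity homomorphism. No integrability is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Following Gromov \cite{Gr}, one calls two countable groups \emph{measure equivalent} (ME) when they act on a common measure space, preserving the measure and commuting with each other, so that each has a fundamental domain of finite positive measure. Passing to a finite index subgroup or dividing by a finite normal subgroup does not change the ME class, but the class is often far larger than these operations account for. This happens for amenable groups, for free groups and for lattices in simple Lie groups.

A group is \emph{ME superrigid} if every group measure equivalent to it is virtually isomorphic to it. After Furman determined the ME classes of higher rank lattices \cite{Fu99a}, the first infinite superrigid groups were found by Kida among mapping class groups \cite{Ki10}. Later examples include certain amalgamated products \cite{Ki11}, surface braid groups \cite{CK}, $\mathrm{Out}(\mathbb F_N)$ for $N\geq 3$ \cite{GH} and generalized Higman groups \cite{HH}. These are highly structured groups, and the proofs exploit their special subgroups. For lattices in $\mathrm{SO}(n,1)$, rigidity was obtained in \cite{BFS} under an integrability assumption.

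A different line of work asks how many ME classes there are. Gaboriau's proportionality theorem for $\ell^2$-Betti numbers \cite{Ga} yields a continuum of them. Ioana and Tucker-Drob \cite{IT} used wreath-like products to construct a continuum of pairwise non-ME torsion-free property (T) groups whose $\ell^2$-Betti numbers all vanish. They also showed that measure equivalence is not smooth on the space $\mathcal G_{\mathrm{fg}}$ of marked finitely generated groups, which answered a question of Thomas. We refer to \cite{IT} for the related families of Drimbe--Vaes and Fournier-Facio--Sun. These results separate the members of specially built families. They do not determine any ME class, and they leave open how much a typical group shares with the groups measure equivalent to it.

We answer this question for two standard spaces of groups, studied by Champetier \cite{Ch} and Osin \cite{Os21}. Let $\cH_0\subset\mathcal G_{\mathrm{fg}}$ be the set of non-elementary hyperbolic groups with no nontrivial finite normal subgroup, and let $\Htf\subset\cH_0$ consist of the torsion-free ones. Their closures $\bH_0$ and $\bH_{\mathrm{tf}}$ are Polish spaces. A statement holds for a \emph{generic} group in such a space if it holds on a comeager subset.

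\begin{theorem}\label{A}
Let $\Gamma$ be a generic group in $\bH_{\mathrm{tf}}$ or in $\bH_0$. A countable group $\Lambda$ is measure equivalent to $\Gamma$ if and only if it has a finite normal subgroup $K$ with $\Lambda/K\cong\Gamma$.

Moreover, if free ergodic probability measure preserving actions of $\Gamma$ on $X$ and of $\Lambda$ on $Y$ are stably orbit equivalent, then the action of $\Lambda/K$ on $Y/K$ is conjugate to the action of $\Gamma$ on $X$.
\end{theorem}

This is deduced from a cocycle superrigidity theorem which applies to all actions.

\begin{theorem}\label{B}
\begin{enumerate}
\item If $\Gamma$ is generic in $\bH_{\mathrm{tf}}$, then every cocycle $c:X\times\Gamma\to\Gamma$ over an ergodic probability measure preserving action is cohomologous to the trivial homomorphism or to the identity.
\item If $\Gamma$ is generic in $\bH_{\mathrm{tf}}$ or in $\bH_0$, then every cocycle arising from an ME coupling of $\Gamma$ with itself is cohomologous to the identity.
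\end{enumerate}
\end{theorem}

The algebraic properties of generic groups now pass to entire ME classes.

\begin{corollary}\label{C}
\begin{enumerate}
\item There is a continuum of pairwise non-isomorphic infinite simple torsion-free groups with property (T), each of which is the only torsion-free group in its ME class. No group in these classes contains $\mathbb F_2$.
\item There is a continuum of ME classes which consist entirely of infinite torsion groups with property (T).
\item In both $\bH_{\mathrm{tf}}$ and $\bH_0$ there is a comeager Borel set of simple groups on which measure equivalence coincides with isomorphism and is not smooth.
\end{enumerate}
\end{corollary}

Thus the continuum of classes and the non-smoothness found in \cite{IT} are generic phenomena. We do not recover the vanishing of $\ell^2$-Betti numbers or the universality statements of \cite{IT}. Parts (1) and (2) should be compared with the theorem of Gaboriau and Lyons \cite{GL} that every nonamenable group contains $\mathbb F_2$ in a measurable sense: in general one cannot obtain an actual free subgroup by passing to a measure equivalent group. All the superrigid groups cited above contain free subgroups. By contrast, every proper subgroup of a generic group in $\bH_{\mathrm{tf}}$ is abelian, so there is no pattern of subgroups to work with. Our proof uses the shape of the relations instead. It has four ingredients.

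\begin{enumerate}
\item (Theorem \ref{integrable}) There is a torsion-free hyperbolic property (T) group $\Gamma_*$ such that every cocycle over an ergodic action of a quotient of $\Gamma_*$, with any finitely generated target, is cohomologous to an integrable one.
\vskip 0.05in
\item (Proposition \ref{dense}) Adding exponentially many random relators
\[
(w_1u_1w_1)(w_2u_2w_2)\cdots(w_ku_kw_k)
\]
to a hyperbolic property (T) group gives a hyperbolic group in which every almost geodesic loop at the relevant scale reads some long word twice, up to a small error. A generic group has such \emph{repeating relations} at infinitely many scales.
\vskip 0.05in
\item (Theorem \ref{CR}) If $\Gamma$ has property (T) and repeating relations, then for every integrable cocycle $c:X\times\Gamma\to\Gamma$ the two cocycles $c(x,g)$ and $c(y,g)$ over $X\times X$ are intertwined.
\vskip 0.05in
\item (Proposition \ref{outer}) One random relator of the above form destroys any given outer automorphism.
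\end{enumerate}

The idea behind (3) is as follows. The cocycle maps some relator to an almost geodesic loop, and this loop must contain a repetition. By the spectral gap, a repetition can only come from the two copies of some $w_i$. These are read at nearly independent points $x,y\in X$, because $u_i$ lies between them. So $c(x,w)$ and $c(y,w)$ are correlated for a long random word $w$, and property (T) turns this correlation into an intertwiner. Once (1)--(3) are in place, Popa's untwisting argument \cite{Po} produces a homomorphism, which is inner for ME cocycles by (4). Furman's method \cite{Fu99a,Fu99b} then leads from Theorem \ref{B} to Theorem \ref{A}.

The quotients in (2) are a variant of the random quotients of Gromov \cite{Gr} and Ollivier \cite{Oll}, and we control them by Olshanskii's small cancellation theory \cite{Ol,OOS}. The group in (1) is one of \.Zuk's random triangular groups \cite{Zu}. The correction procedure used for it is in the spirit of local-to-global arguments for high dimensional expanders \cite{KKL}.

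\subsection*{AI tool disclosure} This paper, including its proofs, was written by an AI model.

\section{Preliminaries}

\subsection{Terminology}
All measure spaces are standard. Probability measure preserving (\emph{pmp}) actions on $(X,\mu)$ are written on the right. A \emph{cocycle} is a measurable map $c:X\times\Gamma\to\Lambda$ with $c(x,gh)=c(x,g)c(xg,h)$ almost everywhere. For measurable $\varphi:X\to\Lambda$, the cocycle $c^\varphi(x,g)=\varphi(x)^{-1}c(x,g)\varphi(xg)$ is \emph{cohomologous} to $c$.

In a group with a finite generating set we write $|g|$ for the word length, $d(g,h)=|g^{-1}h|$ for the word metric, and $B(r)$ for the ball of radius $r$ about $e$. A cocycle with finitely generated target is \emph{integrable} if $\int|c(x,g)|\,d\mu(x)<\infty$ for all $g$. A group is \emph{ICC} if its nontrivial conjugacy classes are infinite. Infinite simple groups and groups in $\cH_0$ are ICC.

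\subsection{Measure equivalence}
An \emph{ME coupling} of $\Lambda$ and $\Gamma$ is a $\sigma$-finite measure space $\Omega$ with commuting measure preserving actions of $\Lambda$ on the left and $\Gamma$ on the right, each with a fundamental domain of finite positive measure. A fundamental domain $X$ for $\Lambda$ identifies $\Omega$ with $\Lambda\times X$, and then
\[
(h,x)g=(hc(x,g),xg)
\]
for a pmp action of $\Gamma$ on $X$ (with normalized measure) and a cocycle $c$. We call $c$ an \emph{ME cocycle}. Its restriction to almost every ergodic component of $X$ is again an ME cocycle \cite[Lemma 2.2]{Fu99a}.

\begin{lemma}\label{icc}
Let $c:X\times\Gamma\to\Lambda$ be an ME cocycle with $\Lambda$ ICC. Let $(m_x)_{x\in X}$ be a measurable family of probability measures on $\Lambda$ such that
\begin{equation}\label{conj}
m_{xg}=c(x,g)^{-1}\,m_x\,c(x,g)\quad\text{for all $g$ and almost all $x$.}
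\end{equation}
Then $m_x=\delta_e$ almost everywhere.
\end{lemma}

\begin{proof}
The map $(h,x)\mapsto hm_xh^{-1}$ on $\Omega$ is $\Gamma$-invariant and $\Lambda$-equivariant. Its average over the finite measure space $\Omega/\Gamma$ is a conjugation invariant probability measure on $\Lambda$, and so equals $\delta_e$.
\end{proof}

\subsection{Marked groups and random words}
Let $\mathcal G_m$ be the compact space of quotients of the free group on $a_1,\dots,a_m$. Two such \emph{marked groups} are close if they satisfy the same relations up to a large length. The space $\mathcal G_{\mathrm{fg}}$ is the increasing union of its clopen subsets $\mathcal G_m$, so it suffices to prove genericity statements in each $\mathcal G_m$. We therefore fix $m\geq2$. From now on $\cH$ denotes either $\Htf\cap\mathcal G_m$ or $\cH_0\cap\mathcal G_m$. All groups in $\bH$ are infinite.

Put $\Sigma=\{e,a_1^{\pm1},\dots,a_m^{\pm1}\}$ and $q=2m+1$, so that $|B(r)|\leq q^r$. A \emph{random word} has independent letters, uniform in $\Sigma$. We use the same symbol for a word and the element that it represents. A marked group has \emph{gap} $\gamma>0$ if
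\[
\Big\|\frac1q\sum_{s\in\Sigma}\pi(s)\Big\|\leq q^{-\gamma}
\]
for every unitary representation $\pi$ without nonzero invariant vectors. Every marked group with property (T) has some gap, and its quotients have the same gap.

Suppose that $\Gamma$ has gap $\gamma$ and preserves a measure $\zeta$ on a space with no invariant subset of finite positive measure. Let $v$ be a word in which $s$ letters are independent and uniform, while the others are fixed. Multiplying the norms of the corresponding operators on $L^2(\zeta)$ gives
\begin{equation}\label{gap}
\EE\,\zeta(Ev\cap E')\leq q^{-\gamma s}\quad\text{whenever }\zeta(E)=\zeta(E')=1.
\end{equation}
In particular, if $\Gamma$ is infinite then $\PP(v=g)\leq q^{-\gamma s}$ for all $g\in\Gamma$.

An \emph{$n$-block} is a word $wuw$ with $w,u\in\Sigma^n$, and $u$ is its \emph{middle}. In a \emph{random block}, $w$ and $u$ are independent random words. In a concatenation of independent random blocks, any $2n$ consecutive letters are independent.

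A sequence $(y_i)$ in a metric space, indexed by an interval of $\Z$, is \emph{$(\ell,r,D)$-straight} if
\[
\big|\,d(y_i,y_j)-\ell|i-j|\,\big|\leq r\quad\text{whenever }|i-j|\leq D.
\]

\begin{lemma}\label{drift}
Let $\Gamma$ be a marked group and $c:X\times\Gamma\to\Gamma$ an integrable cocycle over an ergodic pmp action. There is $\ell\geq0$, the \emph{drift} of $c$, with the following property. Fix $t\geq1$ and $\eta>0$. If $x\in X$ is random and $s_1\cdots s_{3tn}$ is a concatenation of $t$ independent random $n$-blocks, then $i\mapsto c(x,s_1\cdots s_i)$ is $(\ell,\eta n,n)$-straight with probability tending to $1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
First let $s_1,s_2,\dots$ be independent, and let $D(i,j)$ be the distance between the $i$-th and $j$-th terms. This subadditive process is stationary and integrable, and it is ergodic by Kakutani's random ergodic theorem. By Kingman's theorem, $D(0,j)/j$ converges almost surely to a constant $\ell$. Hence $\max_{j\leq2n}|D(0,j)-\ell j|=o(n)$ in probability. Fix $K\geq 1$. By stationarity, the same holds for $D(a,a+j)$, simultaneously for the $K$ values $a=\lfloor 2hn/K\rfloor$, $0\leq h<K$. Given $i\leq j\leq 2n$, take such an $a$ with $0\leq i-a\leq 2n/K+1$. Since $|D(i,j)-D(a,j)|\leq D(a,i)$, we get
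\[
|D(i,j)-\ell(j-i)|\leq 4\ell n/K+o(n),
\]
uniformly in $i,j$. Here $K$ is arbitrary. To pass to blocks, apply this to each of the index intervals $[hn,(h+2)n]$. The letters in such an interval are independent, and the point $xs_1\cdots s_{hn}$ has law $\mu$ and is independent of them.
\end{proof}

\subsection{Hyperbolic groups}\label{hyp}
Let $G$ be a marked group whose Cayley graph is $\delta$-hyperbolic, with $\delta\geq1$. We use the following standard facts; see \cite[Chapters III.H and III.$\Gamma$]{BH} and \cite{CDP}. The implied constants do not depend on $G$.

\begin{enumerate}
\item[(H1)] Let $\ell\in[1/\tau,\tau]$ and $\delta\leq r\leq\eta_0n$, where $\eta_0>0$ is small in terms of $\tau$. Then every $(\ell,r,n)$-straight sequence in $G$ is $(\ell,O(Kr),Kn)$-straight, for every $K\geq1$.

Indeed, cut an index interval into pieces of size between $n/4$ and $n/2$. The Gromov products at the cuts are at most $3r/2$, which is much less than the distances between consecutive cuts. So these distances add up, with a loss of $O(r)$ at each cut.
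\vskip 0.05in
\item[(H2)] Let $y_0,\dots,y_D$ be $(\ell,r,D)$-straight, and let $\sigma$ be a unit speed geodesic whose initial and terminal points are $r$-close to $y_0$ and $y_D$. Then $d(y_a,\sigma(t))=O(r+\delta+|\ell a-t|)$. In particular, two such sequences with close endpoints fellow travel, when each is parametrized by its own speed.
\vskip 0.05in
\item[(H3)] Write $[f]$ for the minimal length of a conjugate of $f\in G$. If $f$ has infinite order, choose a word $W$ of length $[f]$ with $f=aWa^{-1}$. The bi-infinite path $A_f$ through $a$ labelled by the powers of $W$ is an \emph{axis} of $f$. Its subpaths of length at most $[f]$ are geodesic, and we call them \emph{segments}. Axes are quasi-geodesics, with constants depending only on $G$. If $d(x,f^2x)-d(x,fx)$ exceeds a sufficiently large absolute multiple of $\delta$, then $f$ has infinite order,
\[
[f]\geq d(x,f^2x)-d(x,fx)-O(\delta)\quad\text{and}\quad d(x,fx)=[f]+2d(x,A_f)+O(\delta).
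\]
\end{enumerate}

The next statement is \cite[Lemma 4.6]{OOS} for the condition $C(\varepsilon,\mu,\rho)$ with $\mu=1/100$ and a diagram with one boundary section. It matters for us that the fraction $1/100$ does not depend on $G$.

\begin{theorem}[Olshanskii--Osin--Sapir]\label{OOS}
Let $\varepsilon=2\delta$, and let $\mathcal W$ be a finite set of geodesic words in $G$, closed under inversion and cyclic shifts, which are sufficiently long in terms of $\delta$. Assume that $aWa^{-1}=W'$ in $G$ whenever $W,W'\in\mathcal W$ have prefixes $U,U'$ such that $|U|\geq|W|/100$ and $U'=aUb$ in $G$ with $a,b\in B(\varepsilon)$. Let $N$ be the normal closure of $\mathcal W$.

Then $G/N$ is hyperbolic. Every geodesic word representing a nontrivial element of $N$ has a subword equal in $G$ to $aUb$, where $a,b\in B(\varepsilon)$ and $U$ is a prefix of some $W\in\mathcal W$ with $|U|>0.77|W|$.
\end{theorem}

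Part (1) of the following theorem is \cite[Theorems 1 and 2]{Ol}; see also \cite[Theorem 1]{Mi}. Part (2) is Dehn filling of the maximal elementary subgroup containing $g$; see \cite[Theorem 1.1]{Os07} and \cite[Theorem 4.14]{OO}.

\begin{theorem}[Olshanskii, Osin]\label{Ols}
Let $G\in\cH_0$ and let $F\subset G$ be finite.
\begin{enumerate}
\item Let $H_1,\dots,H_r$ be non-elementary subgroups of $G$, none of which normalizes a nontrivial finite subgroup. Then $G$ has a quotient in $\cH_0$ into which $F$ injects and onto which every $H_i$ surjects. If $G$ is torsion-free, the quotient can be taken torsion-free.
\item For every $g\in G$, there is a quotient of $G$ in $\cH_0$ into which $F$ injects and in which $g$ has finite order.
\end{enumerate}
\end{theorem}

\section{Automatic integrability}

This section is devoted to the following result.

\begin{theorem}\label{integrable}
There is a non-cyclic torsion-free hyperbolic group $\Gamma_*$ with property (T) such that the following holds. If $\Gamma$ is a quotient of $\Gamma_*$ and $\Lambda$ is finitely generated, then every cocycle $c:X\times\Gamma\to\Lambda$ over an ergodic pmp action is cohomologous to an integrable cocycle.
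\end{theorem}

Consider a finite presentation whose relators are cyclically reduced words of length three. Its \emph{link} is the multigraph whose vertex set $S$ consists of the generators and their formal inverses, with edges $\{x^{-1},y\}$, $\{y^{-1},z\}$, $\{z^{-1},x\}$ for each relator $xyz$. Let $A$ be the Markov operator of the simple random walk on the link, and let $\nu$ be the probability measure on $S$ proportional to the degree.

If $(g,h)$ is an oriented edge, its relator expresses $g^{-1}h$ as a letter of $S$, and $(g^{-1},g^{-1}h)$ is an oriented edge coming from the same relator. This defines an involution on oriented edges. Hence, for a uniformly random oriented edge $(g,h)$, each of $g$, $h$, $g^{-1}$ and $g^{-1}h$ has law $\nu$. Put $\theta=10^{-4}$.

\begin{lemma}\label{link}
Some non-cyclic torsion-free hyperbolic group $\Gamma_*$ has such a presentation in which $\nu$ has full support, $A$ has norm at most $\theta$ on the functions of mean zero in $L^2(\nu)$, and $A^{10}(g,h)\geq\nu(h)/2$ for all $g,h\in S$.
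\end{lemma}

\begin{proof}
Take $t$ generators, and include each cyclically reduced word of length three independently with probability $t^{-5/3}$. This is the triangular model at density $4/9<1/2$. With probability tending to $1$ as $t\to\infty$, the presentation satisfies a linear isoperimetric inequality and is aspherical \cite[Section 3]{ALS}. The group is then hyperbolic and torsion-free. It is not cyclic, since its Euler characteristic exceeds $1$.

The combinatorial Laplacian $\Delta$ of the link is a sum of independent positive semidefinite matrices of norm at most $6$. Two distinct vertices are joined by $4t+O(1)$ potential edges. So on the orthogonal complement of the constants, the eigenvalues of $\EE\Delta$ are $\kappa(1+O(1/t))$, where $\kappa=8t^{1/3}$. By the matrix Chernoff inequality \cite[Theorem 1.1]{Tr}, the eigenvalues of $\Delta$ on this subspace are $\kappa(1+O(t^{-1/7}))$, outside an event of probability at most $4t\exp(-c\kappa t^{-2/7})=o(1)$, where $c>0$ is absolute. The scalar Chernoff inequality gives the same estimate for all degrees. By the min-max principle, all eigenvalues of $A$ except the top one are $O(t^{-1/7})$. Also $\nu(h)\geq1/(4t)$ for all $h$. Therefore $|A^{10}(g,h)/\nu(h)-1|=O(t^{1-10/7})$, and any large $t$ will do.
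\end{proof}

Fix this presentation. The next lemma is the usual argument of Garland and \.Zuk \cite{Zu}, in the two-sided form of \cite{Op}.

\begin{lemma}\label{trickle}
For every unitary representation $\pi$ of $\Gamma_*$, the spectrum of $P=\sum_g\nu(g)\pi(g)$ lies in $[-2\theta,2\theta]\cup\{1\}$. In particular, $\Gamma_*$ has property (T).
\end{lemma}

\begin{proof}
For a vector $\xi$, the function $F(g)=\pi(g)\xi$ on $S$ has mean $P\xi$ and satisfies $\langle AF,F\rangle=\langle P\xi,\xi\rangle$. Hence $|\langle(P-P^2)\xi,\xi\rangle|\leq\theta\langle(1-P^2)\xi,\xi\rangle$. A spectral value $z\neq1$ thus satisfies $|z|\leq\theta(1+z)\leq2\theta$.
\end{proof}

\begin{lemma}\label{step}
Let $c:X\times\Gamma_*\to\Lambda$ be a cocycle over an ergodic pmp action, with $\Lambda$ finitely generated. Suppose that $(\mu\times\nu)\{|c|>T\}\leq\epsilon\leq1/160$. Then there is $\varphi:X\to\Lambda$ with
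\[
\mu\{\varphi\neq e\}\leq2\epsilon\quad\text{and}\quad(\mu\times\nu)\{|c^\varphi|>42T\}\leq\epsilon/100.
\]
\end{lemma}

\begin{proof}
Put $L_x=\{g\in S:|c(x,g)|>T\}$ and $f(x)=\nu(L_x)$. Call an oriented edge $(g,h)$ of the link \emph{long at $x$} if $d(c(x,g),c(x,h))>T$, that is, if $g^{-1}h\in L_{xg}$. Let $\beta(x)$ be the proportion of edges which are long at $x$. Using the involution, we find
\[
\beta(x)=\sum_g\nu(g)\,(A1_{L_{xg}})(g^{-1})=(Pf)(x)+\sum_g\nu(g)\,u(xg,g^{-1}).
\]
Here $P$ is associated with the representation on $L^2(X)$, and $u(x,g)=(A1_{L_x})(g)-f(x)$. We have $\|u\|_2\leq\theta\sqrt\epsilon$, and $(x,g)\mapsto(xg,g^{-1})$ preserves $\mu\times\nu$. Ergodicity and Lemma \ref{trickle} give $\|Pf-\int f\|_2\leq2\theta\sqrt\epsilon$. So $\|\beta-\int f\|_2\leq3\theta\sqrt\epsilon$, while $\int\beta=\int f\leq\epsilon$. Call $x$ \emph{good} if $\beta(x)\leq1/80$. By Chebyshev's inequality,
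\begin{equation}\label{notgood}
\mu\{x\text{ is not good}\}\leq9\cdot160^2\,\theta^2\epsilon.
\end{equation}

The stationary walk of length $10$ on the link uses an edge long at $x$ with probability at most $10\beta(x)$. The joint law of its endpoints is at least $\frac12\nu\times\nu$. So we can measurably choose $g_x\in S$ such that
\[
U_x=\{h\in S:d(c(x,g_x),c(x,h))>10T\}
\]
satisfies $\nu(U_x)\leq20\beta(x)$. Define $\varphi(x)=c(x,g_x)$ if $f(x)\geq1/2$, and $\varphi(x)=e$ otherwise. Then $\mu\{\varphi\neq e\}\leq2\epsilon$. If $x$ is good, then $\nu(U_x)\leq1/4$ and
\begin{equation}\label{center}
d(\varphi(x),c(x,h))\leq21T\quad\text{for all }h\notin U_x.
\end{equation}
When $f(x)<1/2$, this follows by passing through a letter outside $U_x\cup L_x$.

Call $(x,g)$ \emph{safe} if $x$ is good and $(A1_{U_x})(g)<1/2$. For good $x$, Chebyshev's inequality shows that the unsafe $g$ have measure at most $16\theta^2\nu(U_x)$. Together with \eqref{notgood}, this shows that both $(x,g)$ and $(xg,g^{-1})$ are safe outside a set of measure
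\[
2\,(9\cdot160^2+320)\,\theta^2\epsilon\leq\epsilon/100.
\]
If both are safe, there is an edge $(g,h)$ with $h\notin U_x$ and $g^{-1}h\notin U_{xg}$. By \eqref{center}, both $\varphi(x)$ and $c(x,g)\varphi(xg)$ are then within $21T$ of $c(x,h)=c(x,g)c(xg,g^{-1}h)$. Hence $|c^\varphi(x,g)|\leq42T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integrable}]
By pulling back the action and the cocycle, we may assume $\Gamma=\Gamma_*$. Choose $T$ with $(\mu\times\nu)\{|c|>T\}\leq1/160$, and put $c_0=c$ and $\epsilon_j=100^{-j}/160$. Lemma \ref{step} gives maps $\varphi_j$ and cocycles $c_{j+1}=c_j^{\varphi_j}$ with $\mu\{\varphi_j\neq e\}\leq2\epsilon_j$ and $(\mu\times\nu)\{|c_j|>42^jT\}\leq\epsilon_j$. By the Borel--Cantelli lemma, the product $\varphi=\varphi_0\varphi_1\cdots$ is almost everywhere finite. We have $c^\varphi(x,g)=c_j(x,g)$ unless $\varphi_i(x)\neq e$ or $\varphi_i(xg)\neq e$ for some $i\geq j$. Thus $(\mu\times\nu)\{|c^\varphi|>42^jT\}\leq6\epsilon_j$. Since $42<100$, the function $|c^\varphi(\cdot,g)|$ is integrable for every $g\in S$, and hence for every $g\in\Gamma_*$.
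\end{proof}

\section{Cocycle rigidity}

We now isolate the property of generic groups which forces cocycles to untwist.

\begin{definition}\label{rep}
Let $k>\tau\geq2$ be integers, let $\eta>0$, let $n$ be a multiple of $3\tau^2$, and put $b=n/(3\tau^2)$. A \emph{repetition} in a sequence $(y_i)$ in a marked group $\Gamma$ is a pair of indices $i,j$ with
\[
2b\leq j-i\leq3\tau n-b\quad\text{and}\quad y_i^{-1}y_{i+b}\in B(n/\tau^3)\;y_j^{-1}y_{j+b}\;B(n/\tau^3).
\]
A \emph{window} is a $(\tau+1)$-tuple of $n$-blocks. We say that $\Gamma$ satisfies $\mathrm R(\tau,k,\eta,n)$ if the following hold.
\begin{enumerate}
\item[(R1)] Let $\mathcal B$ be any set containing at most a proportion $1/(4k)$ of all windows. Then there are $n$-blocks $z_h$, $h\in\Z/k\Z$, such that $z_1\cdots z_k=e$ in $\Gamma$ and $(z_h,\dots,z_{h+\tau})\notin\mathcal B$ for all $h$.
\item[(R2)] Every $3kn$-periodic sequence $y:\Z\to\Gamma$ which is $(\ell,\eta n,n)$-straight for some $\ell\in[1/\tau,\tau]$ has a repetition.
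\end{enumerate}
We say that $\Gamma$ has \emph{repeating relations} if for every sufficiently large $\tau$ there are $k$ and $\eta$ such that $\mathrm R(\tau,k,\eta,n)$ holds for infinitely many $n$.
\end{definition}

Each condition $\mathrm R(\tau,k,\eta,n)$ depends only on the relations of $\Gamma$ up to some fixed length, so it defines a clopen subset of $\mathcal G_m$.

\begin{theorem}\label{CR}
Let $\Gamma$ be a marked group with property (T) and repeating relations, and let $c:X\times\Gamma\to\Gamma$ be an integrable cocycle over an ergodic pmp action. Then the action
\[
(x,y,h)g=\big(xg,\,yg,\,c(x,g)^{-1}h\,c(y,g)\big)
\]
on $X\times X\times\Gamma$ has an invariant set of finite positive measure.
\end{theorem}

\begin{proof}
Assume that there is no such set. Then the action $(x,h)g=(xg,hc(x,g))$ on $X\times\Gamma$ has none either. Indeed, the fibers $F(x)$ of such a set would have constant finite size, and the sets $F(x)^{-1}F(y)$ would be the fibers of an invariant subset of $X\times X\times\Gamma$.

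Let $\Gamma$ have gap $\gamma$. Let $v$ be a random word of length $s$ and let $x,y\in X$ be random points, all independent. For arbitrary measurable $\Gamma$-valued maps $f,f'$ we have
\begin{align}
\PP\big(f(x)c(x,v)=f'(xv)\big)&\leq q^{-\gamma s},\label{one}\\
\PP\big(c(x,v)^{-1}f(x,y)c(y,v)=f'(xv,yv)\big)&\leq q^{-\gamma s},\label{two}\\
\PP\big(f(x)=f'(xv)\big)&\leq\PP\big(f(x)=f'(y)\big)+q^{-\gamma s}.\label{three}
\end{align}
The first two are \eqref{gap} applied to the graphs of $f$ and $f'$. For the third, let $E_h=f^{-1}(h)$ and $E_h'=f'^{-1}(h)$. The gap on $L^2(X)\ominus\mathbb C1$ gives
\[
\EE\,\mu(E_hv\cap E'_h)\leq\mu(E_h)\mu(E_h')+q^{-\gamma s}\sqrt{\mu(E_h)\mu(E_h')},
\]
and we sum over $h$ using the Cauchy--Schwarz inequality.

By \eqref{one}, $\PP(|c(x,v)|\leq r)\leq q^{r-\gamma s}$. So the drift $\ell$ of $c$ is at least $\gamma$. Fix a large $\tau>18/\gamma$ with $\ell\in[1/\tau,\tau]$. Let $k,\eta$ be as in Definition \ref{rep}, and let $n\to\infty$ through values for which $\mathrm R(\tau,k,\eta,n)$ holds. Let $s_1\cdots s_T$, where $T=3(\tau+1)n$, be the word spelled by a uniformly random window, and put $Y_i=c(x,s_1\cdots s_i)$.

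\begin{claim}\label{norep}
Let $0\leq i$, $i+2b\leq j\leq T-b$ and $a,a'\in\Gamma$. Then
\[
\PP\big(Y_i^{-1}Y_{i+b}=a\,Y_j^{-1}Y_{j+b}\,a'\big)\leq2q^{-\gamma b/3}.
\]
\end{claim}

\begin{proof}
Call positions $p$ and $p+2n$ \emph{twins} if they are corresponding positions in the two copies of $w$ in one block $wuw$. Twins carry the same letter, and apart from this the letters are independent. Consider the intervals of positions $I=(i,i+b]$, $I'=(j,j+b]$ and $H=(i,j+b]$. Let $v,v'$ be the words on $I,I'$. The event depends only on the letters in $H$ and on the point $xs_1\cdots s_i$, which has law $\mu$ and is independent of all letters.

There is an interval $J$ of $b$ positions, lying between $I$ and $I'$, none of which has a twin in $H$. If $H$ contains no pair of twins, any such interval works. Otherwise $H$ contains an entire middle, of length $n\geq3b$, and we take $J$ inside it.

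Condition on the letters in $H\setminus J$. Let $v_J$ be the word on $J$, and let $x_1$ be the point of $X$ reached at the start of $J$. Then $Y_i^{-1}Y_{i+b}$ is a function of $x_1$, and $aY_j^{-1}Y_{j+b}a'$ is a function of $x_1v_J$. By \eqref{three} and the invariance of $\mu$, our probability is at most
\begin{equation}\label{decoupled}
q^{-\gamma b}+\PP\big(c(x,v)=a\,c(y,v')\,a'\big),
\end{equation}
where $x$, $y$ and the pair $(v,v')$ are independent.

Since $b\leq n$, the positions in $I$ with a twin in $I'$ form an interval, possibly empty. So we can write $v=v_1v_0v_2$, where $v_0$ has length at least $b/3$ and either none or all of its positions have twins in $I'$. Condition on the letters which are independent of $v_0$, and put $x'=xv_1$. Then
\[
c(x,v)=c(x,v_1)\,c(x',v_0)\,c(x'v_0,v_2).
\]
In the first case we also condition on $y$. The event in \eqref{decoupled} then has the form \eqref{one} for the point $x'$ and the word $v_0$. In the second case $v'=v_1'v_0v_2'$. With $y'=yv_1'$, the event reads
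\[
c(x',v_0)^{-1}\big[c(x,v_1)^{-1}a\,c(y,v_1')\big]c(y',v_0)=c(x'v_0,v_2)\,a'^{-1}\,c(y'v_0,v_2')^{-1},
\]
which has the form \eqref{two}. In both cases its probability is at most $q^{-\gamma b/3}$.
\end{proof}

By Claim \ref{norep}, the probability that $(Y_i)$ has a repetition is at most
\[
2T^2q^{2n/\tau^3-\gamma n/(9\tau^2)},
\]
which tends to $0$ since $\tau>18/\gamma$. Call a pair consisting of a window and a point $x$ \emph{bad} if the associated sequence $(Y_i)$ has a repetition or is not $(\ell,\eta n,n)$-straight. In view of Lemma \ref{drift}, a random pair is bad with probability $o(1)$. Let $\mathcal B$ be the set of windows which are bad for a set of points of measure at least $1/(2k)$. For large $n$, Markov's inequality shows that $\mathcal B$ has proportion at most $1/(4k)$.

Let $z_1,\dots,z_k$ be given by (R1). Let $(g_i)_{i\in\Z}$ be the $3kn$-periodic path in $\Gamma$ which starts at $g_0=e$ and reads $z_1\cdots z_k$ repeatedly. As $\mu$ is invariant, for a set of $x$ of measure at least $1/2$, none of the $k$ pairs $\big((z_{h+1},\dots,z_{h+\tau+1}),\,xg_{3nh}\big)$ is bad. Every index interval of length at most $3\tau n$ lies in the range of one of these windows. So for almost every such $x$, the periodic sequence $y_i=c(x,g_i)$ is $(\ell,\eta n,n)$-straight and has no repetition. This contradicts (R2).
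\end{proof}

The proof of the next corollary adapts \cite[Theorem 3.1]{Po}.

\begin{corollary}\label{CR2}
In the setting of Theorem \ref{CR}, assume that $\Gamma$ is infinite and simple. Then either $c$ is cohomologous to a homomorphism, or there is a measurable family of probability measures $m_x\neq\delta_e$ on $\Gamma$ which satisfies \eqref{conj}.
\end{corollary}

\begin{proof}
Finitely generated linear groups are residually finite, so $\Gamma$ has no nontrivial finite dimensional unitary representation. Hence $X\times X$ is ergodic. The fibers $F(x,y)\subset\Gamma$ of the set given by Theorem \ref{CR} are therefore finite and nonempty almost everywhere, and
\[
F(xg,yg)=c(x,g)^{-1}F(x,y)\,c(y,g).
\]
Let $m_x$ be the average over $(y,z)\in X^2$ of the uniform measure on $F(x,y)F(y,z)F(x,z)^{-1}$. Then \eqref{conj} holds. By ergodicity, we may assume that $m_x=\delta_e$ almost everywhere. In this case $F$ is single valued and $F(x,y)F(y,z)=F(x,z)$. For a typical $z$, the map $\varphi=F(\cdot,z)$ satisfies $F(x,y)=\varphi(x)\varphi(y)^{-1}$. The equivariance of $F$ now says that $c^\varphi(x,g)=c^\varphi(y,g)$ for almost all $(x,y)$. So $c^\varphi$ is a homomorphism.
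\end{proof}

\section{Random quotients with repeating relations}

In this section we prove the following two propositions.

\begin{proposition}\label{dense}
For every integer $\tau\geq2$ there are $k$ and $\eta$ with the following property. If $G\in\cH$ has gap $1/\tau$, then for all large multiples $n$ of $3\tau^2$ there is a quotient $G_n\in\cH$ of $G$ satisfying $\mathrm R(\tau,k,\eta,n)$, and $G_n\to G$.
\end{proposition}

\begin{proposition}\label{outer}
Let $G\in\cH$ have property (T), and let $\phi$ be a non-inner automorphism of $G$. Then there are quotients $G/N_n\in\cH$ converging to $G$ such that $\phi(N_n)\not\subset N_n$.
\end{proposition}

Fix $\tau\geq 2$ and a $\delta$-hyperbolic $G\in\cH$ with gap $1/\tau$. Let $\ell_0$ be the drift of the identity of $G$, viewed as a cocycle over a point. By \eqref{gap} and the bound on the size of balls, $\ell_0\in[1/\tau,1]$. Put
\[
k=10^4\tau^3,\qquad L=3kn,\qquad M=\ell_0L.
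\]
Throughout the section $n$ is large in terms of $G$ and $\tau$. Constants in $O(\cdot)$ depend \emph{only on $\tau$}. The word \emph{bounded} refers to bounds which may depend on $G$, but not on $n$.

\subsection{Typical relators}
A \emph{relator} is a concatenation $R$ of $k$ $n$-blocks. In a \emph{random relator} the blocks are random and independent. Let $p^R:\Z\to G$ be the path with $p^R_0=e$ that reads $R$ periodically, so that $p^R_{i+L}=Rp^R_i$. For an interval of positions $J=(i,j]$, put $R_J=(p^R_i)^{-1}p^R_j$.

By Lemma \ref{drift}, applied to pairs of cyclically consecutive blocks, there is a sequence $r_n=o(n)$ such that a random relator satisfies (T1) below with probability tending to $1$. We may take $r_n\geq\sqrt n$. Choose integers $t_n,s_n$ with $r_n=o(t_n)$, $t_n=o(s_n)$ and $s_n=o(n)$. Call $R$ \emph{typical} if the following hold.
\begin{enumerate}
\item[(T1)] The path $p^R$ is $(\ell_0,r_n,n)$-straight.
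\item[(T2)] Let $J,J'$ be intervals of $s_n$ positions which are disjoint modulo $L$, with $J$ inside a middle. Then $R_J\notin B(t_n)R_{J'}^{\pm1}B(t_n)$.
\item[(T3)] If $u$ is a middle of $R$ and $h\in B(2s_n)\setminus\{e\}$, then $u^{-1}hu\notin B(2s_n)$.
\end{enumerate}

A random relator is typical with probability tending to $1$. Indeed, the letters of a middle are independent of all other letters of $R$. So by \eqref{gap}, condition (T2) fails with probability at most $2L^2q^{2t_n-s_n/\tau}$. Since $G$ is ICC, \eqref{gap} also applies to the conjugation action on $G\setminus\{e\}$. So (T3) fails with probability at most $kq^{4s_n-n/\tau}$.

Call relators $R,R'$ \emph{separated} if $R_J\notin B(n)(R'_{J'})^{\pm1}B(n)$ for all intervals $J,J'$ of $L/1000$ positions. Such an interval contains $10\tau^3n$ positions belonging to middles. Hence for independent random relators,
\begin{equation}\label{sep}
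\PP(R,R'\text{ are not separated})\leq2L^2q^{2n-10\tau^2n}.
\end{equation}

\begin{lemma}\label{quotient}
Let $n$ be large, let $\mathcal R$ be a nonempty set of pairwise separated typical relators, and let $N$ be its normal closure in $G$.
\begin{enumerate}
\item If $g\in N\setminus\{e\}$, then every geodesic $[e,g]$ passes within $O(r_n)$ of both $hp^R_i$ and $hp^R_{i+3L/4}$, for some $h\in G$, $R\in\mathcal R$ and $i\in\Z$. In particular $|g|\geq M/2$.
\item The group $G/N$ belongs to $\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\in\mathcal R$. By (T1) and (H1), the path $p^R$ is $(\ell_0,O(r_n),2L)$-straight. By (H3), $R$ has infinite order, $[R]=M+O(r_n)$, and $e$ is within $O(r_n)$ of an axis $A_R$. Both $p^R$ and $A_R$ are invariant under $R$, so by (H2) they fellow travel at distance $O(r_n)$, with speeds $\ell_0$ and $1$. We call the translates $hA_R$, for $h\in G$ and $R\in\mathcal R$, \emph{relator lines}.

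\begin{claim}\label{overlap}
Suppose that $hA_R$ and $h'A_{R'}$ contain segments of length at least $M/500$ whose corresponding endpoints are $r_n$-close. Then $R=R'$ and $h^{-1}h'\in\langle R\rangle$.
\end{claim}

\begin{proof}
We may assume $h=e$. By (H2) there are $i,j$ and a sign such that
\[
d\big(p^R_{i+a},\,h'p^{R'}_{j\pm a}\big)\leq t_n\quad\text{for }0\leq a\leq L/1000.
\]
So every interval $J\subset(i,i+L/1000]$ has a partner $J'$, of the same size, with $R_J\in B(t_n)(R'_{J'})^{\pm1}B(t_n)$. Separation forces $R=R'$. Choose a middle $U=(a,a+n]$ inside $(i,i+L/1000]$.

If the sign is negative, passing to partners is a reflection of the circle $\mathbb R/L\Z$, which has at most one fixed point in $U$. An interval $J\subset U$ of $s_n$ positions which avoids this point is disjoint from its partner, contrary to (T2). So the sign is positive. After multiplying $h'$ on the right by a power of $R$, we have $|j-i|\leq L/2$. Now (T2) gives $|j-i|<s_n$. Hence $h'$ moves both $p^R_a$ and $p^R_{a+n}$ by at most $t_n+s_n\leq2s_n$. Applying (T3) to $(p^R_a)^{-1}h'p^R_a$ gives $h'=e$.
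\end{proof}

Let $\mathcal W$ consist of the cyclic shifts of the words defining the axes $A_R$, and their inverses. Let $W,W',U,U',a,b$ be as in the hypothesis of Theorem \ref{OOS}. The periodic paths which read $W'$ from $e$ and $W$ from $a$ are oriented relator lines. Claim \ref{overlap} applies to their segments $U'$ and $U$. So both are the same line $hA_R$, and both $W'$ and $aWa^{-1}$ have the form $hR^{\pm1}h^{-1}$. The signs agree, because two long segments of a quasi-geodesic with close initial points and close terminal points have the same orientation. Thus Theorem \ref{OOS} applies. It shows that $G/N$ is hyperbolic, and that
\begin{equation}\label{green}
\begin{gathered}
\text{every geodesic joining distinct points of a coset of $N$ has, in a bounded}\\
\text{neighborhood, a segment of a relator line of length at least $0.76M$.}
\end{gathered}
\end{equation}
This proves (1). For (2) we need one more observation.

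\begin{claim}\label{periodic}
Let $f\in G$ have infinite order. If a segment $\sigma$ of a relator line lies in a bounded neighborhood of $A_f$ and has length at least $[f]+M/10$, then $f\in N$.
\end{claim}

\begin{proof}
The segment $\sigma$ is at bounded Hausdorff distance from a subpath $\alpha$ of $A_f$, with corresponding endpoints boundedly close. Replacing $f$ by $f^{-1}$ if necessary, assume that $f$ translates $A_f$ in the direction of $\alpha$. Let $\sigma_0$ be the initial part of $\sigma$ of length $\lceil M/20\rceil$. Its endpoints are boundedly close to two points of $\alpha$, each of which is followed by more than $[f]$ edges of $\alpha$. The images of these points under $f$ lie on $\alpha$. So the endpoints of $f\sigma_0$ are boundedly close to $\sigma$. If $\sigma\subset hA_R$, Claim \ref{overlap} gives $h^{-1}fh\in\langle R\rangle$.
\end{proof}

We show that every nontrivial element $\bar f\in G/N$ of finite order has a lift of finite order. Choose a lift $f$ with $[f]$ minimal, and suppose that it has infinite order. Some nontrivial power of $f$ lies in $N$. So by \eqref{green}, a segment $\sigma$ of a relator line $hA_R$, of length at least $0.76M$, is boundedly close to $A_f$. Since $f\notin N$, Claim \ref{periodic} gives $[f]>0.6M$. A part of $\sigma$ of length $\lceil0.55M\rceil$ therefore has endpoints boundedly close to those of a segment of $A_f$, whose length is $0.55M+o(n)$. Modulo $N$, we may replace this part by the rest of the relator. So the label of the segment of $A_f$ is equal in $G/N$ to a word of length $0.45M+o(n)$. This shortens a cyclic shift of the word defining $A_f$, contrary to the minimality of $[f]$. In particular, $G/N$ is torsion-free if $G$ is.

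Next we rule out finite normal subgroups. The group $G$ has finitely many conjugacy classes of nontrivial torsion elements. Fix representatives $f_i$, independently of $n$. As $G\in\cH_0$, it acts faithfully on its boundary, in which attracting fixed points are dense. So there are elements $g_i$ of infinite order such that no positive power of $g_i$ commutes with $f_i$. Suppose that $G/N$ has a nontrivial finite normal subgroup. By the previous paragraph, it contains the image of some $f_i$. Then $g_i^tf_ig_i^{-t}f_i^{-1}\in N\setminus\{e\}$ for some $t\geq1$. A geodesic representing this element is a union of two parts, each boundedly close to a translate of $A_{g_i}$, with bounds independent of $t$. By \eqref{green}, one of these translates is boundedly close to a segment of a relator line of length at least $M/3$. Claim \ref{periodic} gives $g_i\in N$, which contradicts (1) for large $n$.

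Finally, $G/N$ is nontrivial by (1), so it is infinite by what we have just proved. It has property (T), and is therefore non-elementary.
\end{proof}

\subsection{Proofs of the propositions}

\begin{proof}[Proof of Proposition \ref{dense}]
Let $Q=q^{2n(\tau+1)}$ be the number of windows. Sample $2Q$ independent random relators, and let $\mathcal R$ consist of the typical ones. Since $10\tau^2>4\tau+6$, estimate \eqref{sep} shows that they are pairwise separated with probability tending to $1$.

Let $\mathcal B$ be a set of at most $Q/(4k)$ windows. With probability at least $3/4-o(1)\geq1/2$, a random relator is typical and none of its $k$ cyclic windows lies in $\mathcal B$. The probability that none of the sampled relators has this property is at most $2^{-2Q}$. There are at most $2^Q$ sets $\mathcal B$. So we can choose the sample so that $\mathcal R$ is pairwise separated and contains such a relator for every $\mathcal B$. Let $G_n=G/N$ be the corresponding quotient. It satisfies (R1). By Lemma \ref{quotient}, $G_n\in\cH$ and $G_n\to G$.

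We verify (R2) for $\eta\leq1$ small in terms of $\tau$. We may assume $r_n\leq\eta n$. Let $y:\Z\to G_n$ be $L$-periodic and $(\ell,\eta n,n)$-straight, with $\ell\in[1/\tau,\tau]$. For $|i-j|\leq n$ we have $|y_i^{-1}y_j|\leq(\tau+1)n$. Nontrivial elements of $N$ have length at least $M/2>3(\tau+1)n$. Hence the shortest lifts of these increments to $G$ are unique and compatible with multiplication. So $y$ lifts to an $(\ell,\eta n,n)$-straight sequence $\tilde y$ in $G$. By (H1), $\tilde y$ is $(\ell,O(\eta n),L)$-straight. In particular $\tilde y_0^{-1}\tilde y_L$ is a nontrivial element of $N$.

By Lemma \ref{quotient}(1) and (H2), part of $\tilde y_0,\dots,\tilde y_L$ fellow travels a translate of $3L/4$ steps of some $p^R$, in one of the two directions. The inverse of a block is a block. Taking a block near the center of this piece, we obtain a path $p_0,\dots,p_{3n}$ in $G$ which reads a block, and an index $i$, such that
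\[
d(p_a,\tilde y_{i+a'})=O(\eta n)\quad\text{whenever }0\leq a\leq3n\text{ and }|\ell_0a-\ell a'|\leq2\tau.
\]
Put $j=i+\lfloor2n\ell_0/\ell\rfloor$ and $b'=\lfloor b\ell/\ell_0\rfloor$, where $b=n/(3\tau^2)$. Since $\tau^{-2}\leq\ell_0/\ell\leq\tau$, we have $2b\leq j-i\leq3\tau n-b$ and $b'\leq n$. As the path reads a block,
\[
p_0^{-1}p_{b'}=p_{2n}^{-1}p_{2n+b'}.
\]
These four points are within $O(\eta n)$ of $\tilde y_i$, $\tilde y_{i+b}$, $\tilde y_j$ and $\tilde y_{j+b}$, respectively. Hence
\[
y_i^{-1}y_{i+b}\in B(O(\eta n))\;y_j^{-1}y_{j+b}\;B(O(\eta n)).
\]
The implied constants depend only on $\tau$. So for $\eta$ small in terms of $\tau$ alone, $(i,j)$ is a repetition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{outer}]
The drift $\ell_1$ of $\phi$, viewed as a cocycle over a point, is positive because $\phi$ is bi-Lipschitz. Choose $\tau$ so that $G$ has gap $1/\tau$ and $\ell_1\in[1/\tau,\tau]$. Let $R$ be a random relator and $N$ its normal closure. By Lemma \ref{drift}, we can choose $r_n$ so that, with probability tending to $1$, $R$ is typical and $\phi\circ p^R$ is $(\ell_1,r_n,n)$-straight. By Lemma \ref{quotient}, it suffices to show that these two conditions hold together with $\phi(R)\in N$ only with probability $o(1)$.

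Suppose that all three hold. By Lemma \ref{quotient}(1), (H1) and (H2), part of $\phi(p^R_0),\dots,\phi(p^R_L)$ fellow travels a translate of a piece of $p^R$ at distance $O(r_n)$. This piece contains a middle $U$, and by periodicity we may take $U\subset(0,L]$. So there is a monotone correspondence $J\mapsto J'$, from subintervals of $U$ to subintervals of $(0,L]$, with
\begin{equation}\label{twist}
R_J\in B(t_n)\,\phi(R_{J'})^{\pm1}\,B(t_n),
\end{equation}
where the sign records the direction. If the sign is negative, one of the two halves $J$ of $U$ is disjoint from $J'$. If it is positive, take $J=U$. In either case $J$ contains an interval $J_0$ of at least $n/4$ positions such that either $J_0\cap J'=\varnothing$, or $J_0\subset J'$ and the sign is positive.

Now fix such intervals, the sign, and the two elements of $B(t_n)$ in \eqref{twist}. Condition on all letters outside $J_0$, and put $v=R_{J_0}$. In the first case \eqref{twist} determines $v$. In the second it takes the form $v^{-1}a\phi(v)=a'$, with $a,a'$ fixed. The action $a\cdot g=g^{-1}a\phi(g)$ on $G$ has no finite orbit. Otherwise $\phi$ would agree with an inner automorphism on a finite index subgroup, and hence everywhere, as $G$ is ICC. So in both cases \eqref{gap} bounds the probability by $q^{-n/(4\tau)}$. There are at most $2L^6q^{2t_n}$ choices, and the result follows.
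\end{proof}

\section{Proofs of the main results}

We first collect the generic properties that we need. Parts (3) and (5) below, like the genericity of property (T), are standard applications of Olshanskii's work; compare \cite{Ch}.

\begin{proposition}\label{generic}
A generic $\Gamma\in\bH$ has the following properties.
\begin{enumerate}
\item It is a quotient of $\Gamma_*$, and so has property (T).
\item It has repeating relations.
\item It is infinite and simple.
\item All its automorphisms are inner.
\item In the case of $\Htf$, it is torsion-free and all its proper subgroups are abelian. In the case of $\cH_0$, it is a torsion group.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Given $G_0\in\cH$, apply Theorem \ref{Ols}(1) to the two free factors of $G_0*\Gamma_*$. This shows that the groups $G\in\cH$ which are quotients of $\Gamma_*$ are dense in $\bH$. Each such $G$ is finitely presented, so the set $U_G$ of its marked quotients in $\bH$ is open. The union of the countably many sets $U_G$ is open and dense.

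(2) All groups in $U_G$ have a common gap $\gamma$. Let $\tau\geq\max(2,1/\gamma)$, and let $k,\eta$ be given by Proposition \ref{dense}. For each $n_0$, the set of groups in $U_G$ satisfying $\mathrm R(\tau,k,\eta,n)$ for some $n\geq n_0$ is open. By that proposition it is dense in $U_G$. Now intersect over $\tau$ and $n_0$.

(3) For a word $a$, the set of groups in which $a$ is trivial or normally generates is open. A nontrivial normal subgroup of $G\in\cH$ has full limit set. So it is non-elementary, and any finite subgroup that it normalizes acts trivially on the boundary and is trivial. Theorem \ref{Ols}(1) shows that our open set is dense.

(4) Fix two $m$-tuples of words. The set of groups on which they define mutually inverse non-inner automorphisms is closed. If it had interior, it would contain a neighborhood of some $G\in\cH$ with property (T). This contradicts Proposition \ref{outer}.

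(5) Torsion-freeness is a closed condition. For words $a,b$, the set of groups in which $a,b$ commute or generate is open, and in the torsion-free case it is dense by Theorem \ref{Ols}(1). In the case of $\cH_0$, the set of groups in which $a$ has finite order is open, and it is dense by Theorem \ref{Ols}(2).
\end{proof}

For the rest of the paper, $\Gamma$ has properties (1)--(5).

\begin{proof}[\bf Proof of Theorem \ref{B}]
Let $c:X\times\Gamma\to\Gamma$ be a cocycle over an ergodic pmp action. By Theorem \ref{integrable} we may assume that $c$ is integrable, so Corollary \ref{CR2} applies.

(1) Suppose that its second alternative holds. Let $F(x)$ be the finite nonempty set of elements of $\Gamma\setminus\{e\}$ of maximal $m_x$-mass. By \eqref{conj} and ergodicity, $F(x)=\varphi(x)F\varphi(x)^{-1}$ for a fixed set $F$ and a measurable map $\varphi$. Then $c^\varphi$ takes values in the normalizer of $F$. This subgroup is proper since $\Gamma$ is ICC, so it is abelian. A cocycle from an ergodic pmp action of a property (T) group to a countable amenable group is cohomologous to one with values in a finite subgroup \cite[Theorem 9.1.1]{Zi}. As $\Gamma$ is torsion-free, $c$ is cohomologous to the trivial homomorphism.

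Otherwise $c$ is cohomologous to a homomorphism $\rho$. If $\rho$ is nontrivial, it is injective by simplicity. Its image is then non-abelian, so $\rho$ is onto. Thus $\rho$ is inner, and hence cohomologous to the identity.

(2) Let $c$ be an ME cocycle, and assume first that $X$ is ergodic. Lemma \ref{icc} excludes the second alternative of Corollary \ref{CR2}, so we may assume that $c$ is a homomorphism $\rho$. The right action of $\Gamma$ on $\Gamma\times X$ has a fundamental domain of finite measure. It therefore cannot preserve $\{e\}\times X$, so $\rho$ is nontrivial and hence injective. Each invariant set $h\rho(\Gamma)\times X$ has the fundamental domain $\{h\}\times X$, so $\rho(\Gamma)$ has finite index. Since $\Gamma$ is infinite and simple, $\rho$ is onto, and so it is inner.

For general $X$, consider the action $(x,h)g=(xg,g^{-1}hc(x,g))$ on $X\times\Gamma$. By the ergodic case, it preserves the graph of a function over almost every ergodic component of $X$. The projection of $L^2(X\times\Gamma)$ onto the invariant vectors is the direct integral of the corresponding projections over the components. Applying it to a strictly positive vector, we obtain an invariant $\xi\geq0$ with $\xi(x,\cdot)\neq0$ for almost every $x$. The finite set $F(x)$ on which $\xi(x,\cdot)$ is maximal satisfies $F(xg)=g^{-1}F(x)c(x,g)$. Lemma \ref{icc}, applied to the uniform measures on $F(x)^{-1}F(x)$, shows that $F$ is single valued. Hence $c(x,g)=F(x)^{-1}gF(xg)$.
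\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{A}]
A group is measure equivalent to its quotient by a finite normal subgroup. For the converse we follow Furman \cite{Fu99a}; see also \cite{Ki10,BFS}. Let $(\Omega,\zeta)$ be an ME coupling of $\Lambda$ and $\Gamma$. The quotient of $\Omega\times\Omega$ by the diagonal action of $\Lambda$ is an ME coupling of $\Gamma$ with itself. Write it as $\Gamma\times X$. By Theorem \ref{B}(2), its cocycle has the form $\varphi(x)^{-1}g\varphi(xg)$. The map $(h,x)\mapsto h\varphi(x)^{-1}$ is then equivariant on both sides. This gives $\Psi:\Omega\times\Omega\to\Gamma$ with
\[
\Psi(\lambda\omega g,\lambda\omega'g')=g^{-1}\Psi(\omega,\omega')g'\qquad(\lambda\in\Lambda,\ g,g'\in\Gamma).
\]

The function $\Psi(\omega_1,\omega_2)\Psi(\omega_2,\omega_3)\Psi(\omega_1,\omega_3)^{-1}$ is invariant under the diagonal action of $\Lambda$ and under the actions of $\Gamma$ on $\omega_2$ and $\omega_3$. The quotient of $\Omega^3$ by these actions has finite measure. The remaining action of $\Gamma$, on $\omega_1$, preserves this measure and conjugates the function. Since $\Gamma$ is ICC, the function equals $e$ almost everywhere. So for a typical $\omega_1$, the map $\Phi=\Psi(\omega_1,\cdot)$ satisfies $\Psi(\omega,\omega')=\Phi(\omega)^{-1}\Phi(\omega')$. By the $\Lambda$-invariance of $\Psi$, the element $\rho(\lambda)=\Phi(\lambda\omega)\Phi(\omega)^{-1}$ does not depend on $\omega$. Thus $\rho:\Lambda\to\Gamma$ is a homomorphism, and
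\[
\Phi(\lambda\omega g)=\rho(\lambda)\Phi(\omega)g.
\]

The set $Z=\Phi^{-1}(e)$ is a fundamental domain for $\Gamma$, so $0<\zeta(Z)<\infty$. The group $K=\ker\rho$ preserves $Z$ and has a fundamental domain, so it is finite. Each $\Lambda$-invariant set $\Phi^{-1}(\rho(\Lambda)g)$ has a $\Lambda$-fundamental domain of measure $\zeta(Z)/|K|$. So $\rho(\Lambda)$ has finite index in $\Gamma$, and hence equals $\Gamma$. This proves $\Lambda/K\cong\Gamma$.

If free ergodic actions of $\Gamma$ on $X$ and of $\Lambda$ on $Y$ are stably orbit equivalent, then $\Omega$ can be chosen with $\Lambda\backslash\Omega\cong X$ and $\Omega/\Gamma\cong Y$ \cite[Section 3]{Fu99b}. Then $Y$ is identified with $Z$, on which $\Lambda$ acts by $z\mapsto\lambda z\rho(\lambda)^{-1}$. Since $\rho$ is onto, $X$ is identified with the quotient of $Z$ by $K$. This is the required conjugacy.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{C}]
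The spaces $\bH_{\mathrm{tf}}$ and $\bH_0$ have no isolated points, and their isomorphism invariant Borel subsets are meager or comeager \cite{Os21}. Isomorphism is a countable Borel equivalence relation on them. In either space, let $Z$ be the saturation under isomorphism of a dense $G_\delta$ set of groups satisfying Proposition \ref{generic}. It is Borel and comeager, and it contains continuum many isomorphism classes. Its members are infinite and simple, so by Theorem \ref{A} two of them are measure equivalent only if they are isomorphic. A Borel reduction of this relation to equality would be constant on a comeager set, which is impossible since the classes are countable. This proves (3).

Let $\Gamma\in Z$ and let $\Lambda$ be measure equivalent to $\Gamma$. Then $\Lambda/K\cong\Gamma$ with $K$ finite, so $\Lambda$ is infinite and has property (T). If $\Lambda$ is torsion-free, then $\Lambda\cong\Gamma$. A free subgroup of $\Lambda$ embeds in $\Gamma$, and if $\Gamma$ is a torsion group then so is $\Lambda$. Parts (1) and (2) now follow from Proposition \ref{generic}(5).
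\end{proof}

\end{document}
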